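\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\new}[1]{{\em #1}}

\title{Extremal vertices and the union of fat polytopes in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the union of $n$ fat convex polytopes of $\R^d$, each with a bounded number of facets, has complexity $O(n^{d-1+\varepsilon})$ for every $\varepsilon>0$. The exponent $d-1$ is optimal. This settles the polyhedral case of the conjecture on unions of fat objects in every dimension, extending the three-dimensional theorems of Pach, Safruti and Sharir and of Ezra and Sharir. The bound holds more generally for polyhedra with no two nearly opposite facets. The proof attaches a graph to an extremal vertex of the intersection of $d$ polyhedra, and shows that a cycle of this graph essentially determines one of them from the others.
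\end{abstract}

\maketitle

\section{Introduction}

The combinatorial complexity of a union of geometric objects has been studied since the 1980s, with motivations from motion planning, range searching and geometric optimization. An early result is the linear bound of Kedem, Livne, Pach and Sharir~\cite{KLPS} for pseudo-discs. The union of $n$ simplices of $\R^d$ can have order $n^d$ vertices, but the examples are grids of thin plates. This led to the study of \new{fat} objects, which lie between two concentric balls of comparable radii. We refer the reader to the survey of Agarwal, Pach and Sharir~\cite{APS}.

It is conjectured that the union of $n$ fat convex objects of bounded description complexity has nearly quadratic complexity in $\R^3$, see~\cite[\S 3.1]{APS}. In $\R^d$, the corresponding bound is $O(n^{d-1+\varepsilon})$. The case of polytopes, in arbitrary dimension, is the subject of this paper.

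In the plane, Matou\v{s}ek, Pach, Sharir, Sifrony and Welzl~\cite{MPSSW} proved a nearly linear bound for fat triangles, which Aronov, de Berg, Ezra and Sharir~\cite{ABES} improved to $O(n\log^*n)$. In $\R^3$, the bound $O(n^{2+\varepsilon})$ was obtained by Pach, Safruti and Sharir~\cite{PSS} for fat dihedral wedges and congruent cubes, and then by Ezra and Sharir~\cite{ES} for fat tetrahedra and arbitrary cubes. Aronov, Cheong, Dobbins and Goaoc~\cite{ACDG} showed that the restriction on the description complexity is needed, even for translates of one convex body.

Much less is known in higher dimensions. Boissonnat, Sharir, Tagansky and Yvinec~\cite{BSTY} obtained the bound $O(n^{\lceil d/2\rceil})$ for axis-parallel cubes. Aronov, Efrat, Koltun and Sharir~\cite{AEKS} treated round objects in dimensions three and four, a class which contains no polytope. For polytopes with boundedly many facets, the general estimate on arrangements of polyhedra of~\cite{ABC} gives $O(n^d)$. To our knowledge, no better bound was available for fat polytopes when $d\geq4$, even for congruent cubes in arbitrary orientations.

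We establish here the bound $O(n^{d-1+\varepsilon})$ for fat polytopes in every dimension (Theorem~\ref{th-fat} below, the main result of this paper). Congruent cubes already give order $n^{d-1}$ vertices (Example~\ref{ex-cubes}). The result follows from the same bound for \new{blunt} polyhedra, those in which no two facets have nearly opposite normals (Theorem~\ref{th-blunt}). The conjecture for curved objects is not settled here.

The method has an analogue in the work of Gaubert and Katz on minimal tropical half-spaces. They showed that, at a minimal half-space, every coefficient is blocked by a partner with which it is tight~\cite[Th.~4]{GK}. The graph of tight pairs, which comes from the types of Develin and Sturmfels~\cite{DS}, then tells whether the half-space slides in an infinite family or is determined by support vectors~\cite[Ex.~2 and Th.~5]{GK}. A similar pattern appears in the intersection of $d$ blunt polyhedra. At a suitably extremal vertex, each polyhedron has a partner, and the max-plus eigenvalue controls the cycles of the resulting graph. A cycle then pins down one polyhedron in terms of the others. Thin plates are the sliding case, in which the graph has no arc.

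A preliminary section reduces fat polytopes to blunt polyhedra. The graph is studied in Section~\ref{sec-graph}. In Section~\ref{sec-clean}, we deduce that there are only $O(n^{d-1})$ \new{clean} tuples, meaning sets of $d$ polyhedra whose intersection has no edge met by another polyhedron (Theorem~\ref{th-clean}). These play the role of the special cubes of~\cite{PSS}, and their count is the main new step.

The last section passes from clean tuples to all the vertices of the union. It uses the charging method of Halperin and Sharir~\cite{HS,Sharir}, in the spirit of~\cite{PSS}, and the sampling method of Clarkson and Shor~\cite{CS}. All the proofs are given in full, and none relies on the results in dimensions two and three.

\section{Fat polytopes and blunt polyhedra}\label{sec-prelim}

We fix integers $d\geq2$ and $k\geq1$, and a real number $0<\alpha\leq1$. Unless otherwise stated, constants depend only on $d$, $k$ and $\alpha$. All the polyhedra in our families are closed, convex, and have non-empty interior.

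A polytope is \new{$\alpha$-fat} if it contains a ball of some radius $\rho$ and is contained in the concentric ball of radius $\rho/\alpha$. An \new{$\alpha$-fat prism} is a subset of $\R^d$ isometric to $K_0\times\R^{d-e}$, where $2\leq e\leq d$ and $K_0\subset\R^e$ is an $\alpha$-fat polytope. The fat polytopes of $\R^d$ correspond to $e=d$.

Given a finite family of polyhedra and a point $x$, consider the members having $x$ on their boundary. For each of them, take the affine hull of its smallest face containing $x$. The family is in \new{general position} if, for every $x$, the codimension of the intersection of these flats is the sum of their codimensions. This holds after generic translations of the members. The point $x$ is a \new{vertex of the union} if this intersection is $\{x\}$ and $x$ is interior to no member.

As usual, we measure the \new{complexity} of the union by its number of vertices. For polytopes in general position with at most $k$ facets, the total number of faces on the boundary of the union has the same order. Indeed, each face has a vertex in its closure, and each vertex is incident to boundedly many faces.

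A point $x$ is a \new{regular vertex} of a family if it lies on the boundary of exactly $d$ members, in the relative interior of a facet of each, and these $d$ facets have linearly independent normals. Its \new{level} is the number of other members containing it. In general position, a vertex of the union is either a regular vertex of level zero, or is determined by faces of at most $d-1$ members. For $n$ polyhedra with at most $k$ facets, there are $O(n^{d-1})$ vertices of the second kind. So we only need to count those of the first kind.

We say that a polyhedron is \new{$(k,\alpha)$-blunt} if it has at most $k$ facets and
\begin{equation}\label{e-blunt}
\|\nu+\nu'\|\geq\alpha
\end{equation}
for the inner unit normals $\nu,\nu'$ of any two of its facets. For instance, a wedge with dihedral angle $\theta$ is blunt with $\alpha=\min(1,2\sin(\theta/2))$. The hyperplanes spanned by the facets of a polyhedron are its \new{walls}. A family is \new{generic} if any $d$ or fewer of its walls have linearly independent normals and no $d+1$ of them have a common point.

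We denote by $V_{k,\alpha}(n)$ the maximal number of regular vertices of level zero in a generic family of $n$ polyhedra which are $(k,\alpha)$-blunt.

\begin{lemma}\label{lem-perturb}
Any family of $n$ polyhedra which are $(k,\alpha)$-blunt has at most $V_{k,\alpha/2}(n)$ regular vertices of level zero.
\end{lemma}

\begin{proof}
A small generic perturbation of the walls makes the family generic and preserves~\eqref{e-blunt} with $\alpha/2$ in place of $\alpha$. A regular vertex of level zero is defined by $d$ independent equations and by strict inequalities, so it persists.
\end{proof}

A cube is fat but not blunt. The next lemma removes this difficulty.

\begin{lemma}\label{lem-reduce}
There is a constant $\alpha'>0$ such that any family of $n$ $\alpha$-fat prisms with at most $k$ facets has $O(V_{k+d,\alpha'}(n))$ regular vertices of level zero.
\end{lemma}

\begin{proof}
Let $2\leq e\leq d$. For each unit vector $u\in\R^e$, choose a simplicial cone $T$ containing $u$ in its interior, all of whose unit vectors are within distance $\alpha/3$ of $u$. By compactness, the interiors of finitely many of these cones cover the unit sphere. We fix such a finite family for each $e$. Let $M$ bound the sizes of these families.

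Let $K_0\subset\R^e$ be $\alpha$-fat, with balls of radii $\rho$ and $\rho/\alpha$ centered at $c$. Let $T$ be one of the cones, and $u$ the corresponding unit vector. If a facet of $K_0$ with outer unit normal $\nu$ meets $c+T$ at $x$, then $\langle\nu,x-c\rangle\geq\rho\geq\alpha\|x-c\|$, and so $\langle\nu,u\rangle\geq2\alpha/3$. The unit normal $w$ of a facet of $T$ is orthogonal to some unit vector of $T$, and so $|\langle w,u\rangle|\leq\alpha/3$.

Hence, a sum of two outer normals of the form $\nu+\nu'$ or $\nu+w$ has norm at least $\alpha/3$. The sums $w+w'$ are non-zero, and their norms take finitely many values. It follows that the \new{pieces} $(K_0\cap(c+T))\times\R^{d-e}$ are $(k+d,2\alpha')$-blunt for some constant $\alpha'>0$.

Near any of its boundary points, a prism coincides with one of its pieces. Replace each prism by one of its pieces, chosen uniformly and independently at random. Each regular vertex of level zero remains one with probability at least $M^{-d}$, and Lemma~\ref{lem-perturb} applies to the new family.
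\end{proof}

\section{The graph of an extremal vertex}\label{sec-graph}

In this section and the next, $\sK$ is a generic family of $n$ polyhedra which are $(k,\alpha)$-blunt. We fix a simplex $\Sigma$ whose interior contains all the points where $d$ walls of $\sK$ meet, and such that $\sK\cup\{\Sigma\}$ is generic. The simplex $\Sigma$ is not regarded as a member of the family.

A \new{tuple} is a set $\tau$ of $d$ members of $\sK$ for which
\[
P_\tau:=\Sigma\cap\bigcap_{K\in\tau}K
\]
is non-empty. By genericity, $P_\tau$ is a simple $d$-dimensional polytope, and it has at most $dk+d+1$ facets. A vertex of $P_\tau$ is regular when its $d$ walls belong to $d$ distinct members. Otherwise we call it \new{singular}. A singular vertex is an intersection of walls of $\Sigma$ and of at most $d-1$ members. Therefore, only $O(n^{d-1})$ points occur as singular vertices, over all tuples.

Assume that all the vertices of $P_\tau$ are regular, and write $\tau=\{K_1,\dots,K_d\}$. Each vertex $w$ lies on exactly one wall of each $K_j$. Exactly one edge at $w$ leaves the wall of $K_j$, and its other endpoint $\phi_j(w)$ lies on another wall of $K_j$. The maps $\phi_j$ are involutions. A two-dimensional face of $P_\tau$ lies on walls of $d-2$ distinct members, and its sides lie alternately on walls of the two remaining members. In particular, it has an even number of sides.

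We say that $\tau$ is \new{cubical} if all the vertices of $P_\tau$ are regular and all its two-dimensional faces are quadrilaterals. A vertex $v$ of $P_\tau$ is then called \new{extremal} if it maximizes, among the vertices of $P_\tau$, the absolute value of the determinant of the $d$ unit normals. Maximizing a determinant is the classical device used to construct Auerbach bases.

Fix a cubical tuple and an extremal vertex $v$. Let $x_j$ and $y_j$ be the affine functions with unit gradient, non-negative on $K_j$, which vanish on the wall of $K_j$ through $v$ and through $\phi_j(v)$, respectively. The functions $x_1,\dots,x_d$ are affine coordinates with origin $v$, and we can write
\begin{equation}\label{e-gamma}
y_j=s_j+\sum_{1\leq i\leq d}\gamma_{ji}x_i\;,\qquad s_j>0\;,\quad\gamma_{jj}<0\;.
\end{equation}
The edge from $v$ to $\phi_j(v)$ is given by $0\leq x_j\leq s_j/|\gamma_{jj}|$ and $x_i=0$ for $i\neq j$.

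Set $\beta:=\alpha/(2d)$. The \new{graph} $G_v$ has nodes $1,\dots,d$, and an arc from $j$ to $i\neq j$ when $|\gamma_{ji}|\geq\beta$. Such an arc means that the two walls of $K_j$ approach or recede from each other at a definite rate along the $i$-th edge at $v$. Part~(ii) of the next lemma is the counterpart of the conditions of~\cite[Th.~4]{GK} requiring every index to have a partner.

\begin{lemma}\label{lem-partner}
Let $v$ be an extremal vertex of a cubical tuple. Then:
\begin{enumerate}
\item[(i)] every principal minor of $\Gamma:=(\gamma_{ji})$ has absolute value at most $1$;
\item[(ii)] every node of $G_v$ has an outgoing arc.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the two-dimensional faces are quadrilaterals, the involutions $\phi_j$ commute. Moreover, $\phi_i$ does not change the wall of $K_j$ when $i\neq j$. So, for $S\subset\{1,\dots,d\}$, the image of $v$ under $\prod_{j\in S}\phi_j$ is a vertex lying on the walls $y_j=0$ for $j\in S$ and $x_j=0$ for $j\notin S$. By~\eqref{e-gamma}, the determinant of the normals at this vertex is the determinant at $v$ multiplied by the principal minor of $\Gamma$ indexed by $S$. This proves~(i).

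Let $\sigma:=\sum_{i\neq j}|\gamma_{ji}|$. Then $\|\nabla y_j-\gamma_{jj}\nabla x_j\|\leq\sigma$. The gradients are unit vectors and $\gamma_{jj}<0$, so $|1+\gamma_{jj}|\leq\sigma$, and hence $\|\nabla y_j+\nabla x_j\|\leq2\sigma$. By~\eqref{e-blunt}, we have $\sigma\geq\alpha/2$, which gives~(ii).
\end{proof}

The normals at $v$ may be almost linearly dependent, and individual entries of $\Gamma$ may be arbitrarily large. The next lemma shows that products along cycles remain bounded. It uses the classical diagonal scaling of max-plus spectral theory, see~\cite{Butkovic}, in multiplicative notation.

\begin{lemma}\label{lem-cycle}
There is a constant $\Lambda\geq1$, depending only on $d$, with the following property. If all the principal minors of a real $d\times d$ matrix $(\gamma_{ji})$ have absolute value at most $1$, then
\[
|\gamma_{i_1i_2}\gamma_{i_2i_3}\cdots\gamma_{i_ri_1}|\leq\Lambda^r
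\]
for all distinct indices $i_1,\dots,i_r$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the largest geometric mean of the numbers $|\gamma_{ji}|$ along an elementary cycle, loops included. We must bound $\lambda$, and may assume that $\lambda>0$. Give the pair $(j,i)$ the weight $|\gamma_{ji}|/\lambda$. Let $c_j$ be the largest product of weights along a walk starting at $j$, the empty walk having product $1$. This number is finite because no cycle has product greater than $1$, and we have
\[
|\gamma_{ji}|\,c_i\leq\lambda c_j\qquad\text{for all }i,j\;.
\]
These inequalities are tight along any cycle attaining $\lambda$. Thus, the matrix $\Gamma'$ with entries $\gamma_{ji}c_i/(\lambda c_j)$ has all its entries in $[-1,1]$, and has a cycle of entries of absolute value $1$. Its principal minors of order $r$ have absolute value at most $\lambda^{-r}$.

Suppose that $\lambda$ can be arbitrarily large. Then a sequence of such matrices $\Gamma'$ converges to a matrix which has a cycle of non-zero entries, and whose principal minors all vanish. Take a shortest cycle of non-zero entries in the limit. The principal submatrix indexed by its nodes has no other non-zero entry, since such an entry would close a shorter cycle. The determinant of this submatrix is therefore non-zero, a contradiction.
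\end{proof}

We set $B:=(\Lambda/\beta)^d$. The following proposition collects what we shall need about cubical tuples.

\begin{proposition}\label{prop-triple}
Let $v$ be an extremal vertex of a cubical tuple. There are arcs $l\to j\to m$ in $G_v$, possibly with $l=m$, such that:
\begin{enumerate}
\item[(i)] $s_l\leq s_m$ and $s_j\leq s_m$;
\item[(ii)] $|\gamma_{ab}|\leq B$ for all $a,b\in\{l,j,m\}$;
\item[(iii)] the face $Q$ of $P_\tau$ in the plane $\Pi:=\{x_i=0\text{ for all }i\neq j,m\}$ contains the rectangle
\begin{equation}\label{e-rect}
0\leq x_j\leq\delta\;,\qquad|x_m-s_m/2|\leq\delta\;,\qquad\text{where }\delta:=\beta s_m/(4B)\;.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-partner}(ii), $G_v$ has an elementary cycle, of length at least two. Let $m$ be a node of this cycle for which $s_m$ is largest. Let $j$ be its predecessor on the cycle, and $l$ the predecessor of $j$. Then~(i) holds.

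The diagonal entries satisfy $|\gamma_{aa}|\leq1$ by Lemma~\ref{lem-partner}(i). If $a\neq b$ are on the cycle, close the part of the cycle going from $b$ to $a$ with the pair $(a,b)$. Lemma~\ref{lem-cycle} gives $|\gamma_{ab}|\beta^{d-1}\leq\Lambda^d$, which proves~(ii).

The quadrilateral $Q$ is defined in $\Pi$ by the non-negativity of $x_j$, $x_m$, $y_j$ and $y_m$. Since $|\gamma_{mm}|\leq1$, it contains the segment $x_j=0$, $0\leq x_m\leq s_m$. On this segment, $y_j$ is non-negative and has slope $\gamma_{jm}$. At the midpoint, we therefore have
\[
y_j\geq|\gamma_{jm}|s_m/2\geq\beta s_m/2\;,\qquad y_m=s_m+\gamma_{mm}s_m/2\geq s_m/2\;.
\]
By~(ii), on the rectangle~\eqref{e-rect}, the functions $y_j$ and $y_m$ differ from their values at this midpoint by at most $2B\delta=\beta s_m/2$. So they remain non-negative, as do $x_j$ and $x_m$.
\end{proof}

\begin{example}
Consider $d$ slabs orthogonal to the coordinate axes, which of course violate~\eqref{e-blunt}. Their intersection is a box, $\Gamma$ is minus the identity matrix, and $G_v$ has no arc. Each slab can slide independently of the others without changing this picture. Taking $n/d$ disjoint slabs in each direction gives $(n/d)^d$ disjoint boxes. We next show that a cycle in $G_v$ rules out such behavior.
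\end{example}

\section{Bounding the number of clean tuples}\label{sec-clean}

The \new{load} of an edge of $P_\tau$ is the number of members of $\sK\setminus\tau$ which meet it. The tuple $\tau$ is \new{clean} if all the edges of $P_\tau$ have load zero.

By a \new{plane} of $\sK$ we mean the intersection $\Pi$ of $d-2$ walls belonging to distinct members (the whole space if $d=2$). There are $O(n^{d-2})$ planes. By genericity, a plane determines its walls.

\begin{lemma}\label{lem-disjoint}
Let $\tau\neq\tau'$ be clean tuples, and let $Q$ and $Q'$ be two-dimensional faces of $P_\tau$ and $P_{\tau'}$ lying in the same plane. Then $Q\cap Q'=\emptyset$.
\end{lemma}

\begin{proof}
A member of $\tau'\setminus\tau$ contains $Q'$ and misses the sides of $Q$. So if $Q'$ meets $Q$, then $Q'\subset Q$. But a member of $\tau\setminus\tau'$ contains $Q$ and misses the sides of $Q'$, which makes this inclusion impossible.
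\end{proof}

We also need a packing lemma. It is a variant of the fact underlying well-separated pair decompositions~\cite{CK}, and we prove it with the farthest-point ordering of~\cite{Gonzalez}.

\begin{lemma}\label{lem-pack}
Let $Z$ be a finite subset of a Euclidean plane, and let $C\geq1$. Consider a family of pairwise disjoint discs. Assume that for each disc, of radius $r$ say, there are two points of $Z$ within distance $Cr$ of its center and at distance at least $r/C$ from each other. Then the number of discs is at most $C'|Z|$, where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
Order $Z$ as $z_1,z_2,\dots$, so that each $z_t$ is as far as possible from $\{z_1,\dots,z_{t-1}\}$. Let $r_t$ be this distance, with $r_1:=\infty$. The sequence $(r_t)$ is non-increasing.

Take a disc of radius $r$, and let $t$ be the last index with $r_t\geq r/(4C)$. Every point of $Z$ is within distance $r/(4C)$ of $\{z_1,\dots,z_t\}$. The two points given by the hypothesis are thus within this distance of two distinct points $z_a$ and $z_b$, with $a<b\leq t$. Then
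\[
r/(4C)\leq r_b\leq\|z_a-z_b\|\leq3Cr\;,
\]
and $z_b$ is within distance $2Cr$ of the center. Assign the disc to $z_b$.

The discs assigned to $z_b$ have radius between $r_b/(3C)$ and $4Cr_b$, and their centers are within distance $8C^2r_b$ of $z_b$. Comparing areas shows that their number is bounded in terms of $C$.
\end{proof}

We are now ready to count the clean tuples. Note that the bound involves no extra factor.

\begin{theorem}\label{th-clean}
A generic family of $n$ polyhedra of $\R^d$ which are $(k,\alpha)$-blunt has $O(n^{d-1})$ clean tuples.
\end{theorem}

\begin{proof}
Let $\tau$ be a clean tuple. If $P_\tau$ has a singular vertex, then $\tau$ is the set of members containing this vertex. There are $O(n^{d-1})$ such tuples, so we may assume that all the vertices of $P_\tau$ are regular.

Suppose that a two-dimensional face $Q$ of $P_\tau$, lying in a plane $\Pi$, has at least six sides. Then three of its sides lie on three distinct walls of one member $K$. There are $O(n^{d-1})$ choices for $\Pi$, $K$ and these three walls, and we claim that they determine $\tau$. Otherwise, by Lemma~\ref{lem-disjoint}, the convex set $\Pi\cap K$ would contain two disjoint convex polygons, each touching the same three of its sides. A line strictly separating these polygons would cross the three sides in their relative interiors, which is impossible.

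It remains to count the clean cubical tuples. For each of them, choose an extremal vertex $v$, and let $l,j,m$, $\Pi$ and $Q$ be given by Proposition~\ref{prop-triple}. We distinguish two cases, according to the size of $\gamma_{mj}$.

\smallskip
{\em Case 1: $|\gamma_{mj}|<\beta/2$.} There is no arc from $m$ to $j$, so $l\neq m$. Fix the plane $\Pi$ and the functions $x_m$, $y_m$ and $y_l$. Since $K_l$ is one of the members defining $\Pi$, there are $O(n^{d-1})$ choices. We show that each choice arises from $O(1)$ tuples.

On $\Pi$ we have $y_l=s_l+\gamma_{lj}x_j+\gamma_{lm}x_m$, with $\beta\leq|\gamma_{lj}|\leq B$ and $|\gamma_{lm}|\leq B$. So $(y_l,x_m)$ is a system of affine coordinates on $\Pi$, which depends only on the fixed data. Let $\rho$ be the value of $y_m$ at the origin of this system. This number also depends only on the fixed data, and
\[
\rho=s_m-\gamma_{mj}\,s_l/\gamma_{lj}\in[s_m/2,\,3s_m/2]\;,
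\]
because $s_l\leq s_m$.

In the coordinates $(y_l,x_m)$, the rectangle~\eqref{e-rect} becomes a parallelogram of area $2|\gamma_{lj}|\delta^2$, which is at least a positive constant times $\rho^2$. It lies within distance $O(\rho)$ of the origin, again because $s_l\leq s_m$. By Lemma~\ref{lem-disjoint}, the parallelograms of distinct tuples are disjoint. Hence there are $O(1)$ of them.

\smallskip
{\em Case 2: $|\gamma_{mj}|\geq\beta/2$.} Fix the plane $\Pi$. We show that it arises from $O(n)$ tuples.

Call \new{wedge} a pair of walls of one member, other than the members defining $\Pi$. There are $O(n)$ wedges. Let $h$ and $h'$ be affine functions with unit gradient defining the walls of a wedge $W$. By genericity, they form a system of coordinates on $\Pi$. We call its origin the \new{apex} of $W$. We denote by $\|\cdot\|_W$ the Euclidean norm, on the direction space of $\Pi$, for which these coordinates are orthonormal. The apex and the norm depend only on $W$ and $\Pi$.

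Our tuple provides two wedges, $W_j$ and $W_m$, given by $(x_j,y_j)$ and $(x_m,y_m)$. Let $\|\cdot\|_v$ be the norm for which $(x_j,x_m)$ is orthonormal. The linear parts of the changes of coordinates from $(x_j,x_m)$ to $(x_j,y_j)$ and to $(y_m,x_m)$ have entries bounded by $B$. Their determinants are $\gamma_{jm}$ and $\gamma_{mj}$, which have absolute value at least $\beta/2$. Therefore, $\|\cdot\|_v$ is $C_0$-equivalent to both $\|\cdot\|_{W_j}$ and $\|\cdot\|_{W_m}$, for a constant $C_0$. Here, two norms are $C$-equivalent if their ratio lies in $[1/C,C]$.

In the coordinates $(x_j,x_m)$, the apices of $W_j$ and $W_m$ are
\[
(0,\,-s_j/\gamma_{jm})\qquad\text{and}\qquad(-s_m/\gamma_{mj},\,0)\;.
\]
Since $s_j\leq s_m$, both are within distance $2s_m/\beta$ of $v$ for $\|\cdot\|_v$. Their mutual distance is at least $s_m/B$.

Let $\sN$ be a maximal set of Euclidean norms on the direction space of $\Pi$, no two of which are $2$-equivalent. Every Euclidean norm is $2$-equivalent to an element of $\sN$. Only $O(1)$ elements of $\sN$ are $2C_0$-equivalent to a given Euclidean norm. Indeed, after a linear change of coordinates making this norm the standard one, they form a separated subset of a fixed compact set. For $N\in\sN$, let $Z_N$ be the set of apices of the wedges whose norm is $2C_0$-equivalent to $N$. It follows that
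\begin{equation}\label{e-sum}
\sum_{N\in\sN}|Z_N|=O(n)\;.
\end{equation}

Assign our tuple to a norm $N\in\sN$ which is $2$-equivalent to $\|\cdot\|_v$. The apices of $W_j$ and $W_m$ belong to $Z_N$. By~\eqref{e-rect}, the face $Q$ contains a disc for $N$ of radius $\delta/4$, whose center is within distance $O(s_m)$ of $v$. Since $\delta$ is a constant multiple of $s_m$, this disc and the two apices satisfy the hypothesis of Lemma~\ref{lem-pack} with a constant $C$. The discs of distinct tuples are disjoint by Lemma~\ref{lem-disjoint}. Hence $O(|Z_N|)$ tuples are assigned to $N$. By~\eqref{e-sum}, the plane $\Pi$ arises from $O(n)$ tuples, and summing over the $O(n^{d-2})$ planes concludes the proof.
\end{proof}

\begin{remark}
Extremality of $v$ was used only to bound the principal minors of $\Gamma$, and bluntness only to give each node an outgoing arc. No lower bound on the determinant of the normals at $v$ is assumed. The two properties together produce, on a single plane, coordinates which can be recovered up to bounded distortion from $d-1$ members of the tuple.
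\end{remark}

\section{Relation between clean tuples and the vertices of the union}\label{sec-union}

We fix $0<\varepsilon<1$, and we set
\[
a:=d-1+\varepsilon\;,\qquad A(n):=\max_{1\leq r\leq n}V_{k,\alpha}(r)/r^a\;.
\]
Our aim is to show that $A(n)$ is bounded. We start with two applications of the method of~\cite{CS}.

\begin{lemma}\label{lem-sample}
Let $\sK$ be a generic family of $n$ polyhedra which are $(k,\alpha)$-blunt, and let $2\leq q\leq n$ be an integer. Then:
\begin{enumerate}
\item[(i)] $\sK$ has $O(q^{1-\varepsilon}A(n)\,n^a)$ regular vertices of level at most $q$, with a constant independent of $q$;
\item[(ii)] there are at most $C_q\,n^{d-1}$ tuples all of whose edges have load at most $q$, where $C_q$ depends only on $q$, $d$, $k$ and $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a subfamily $R$ by keeping each member independently with probability $1/q$. A regular vertex of level at most $q$ becomes a regular vertex of level zero of $R$ with probability at least $q^{-d}(1-1/q)^q\geq q^{-d}/4$. The expected number of regular vertices of level zero of $R$ is at most
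\[
A(n)\,\mathbb{E}|R|^a\leq A(n)\big(\mathbb{E}|R|^d\big)^{a/d}=O\big(A(n)(n/q)^a\big)\;,
\]
where we used $n/q\geq1$. Since $d-a=1-\varepsilon$, this proves~(i).

The edges of a tuple as in~(ii) are met by $O(q)$ other members in total. So this tuple is a clean tuple of $R$, for the same simplex $\Sigma$, with a probability bounded below in terms of $q$, $d$ and $k$. Theorem~\ref{th-clean} gives~(ii).
\end{proof}

\begin{theorem}\label{th-blunt}
For every $\varepsilon>0$, any family of $n$ polyhedra of $\R^d$ which are $(k,\alpha)$-blunt has $O(n^{d-1+\varepsilon})$ regular vertices of level zero. The constant depends only on $d$, $k$, $\alpha$ and $\varepsilon$.
\end{theorem}

\begin{proof}
We may assume that $\varepsilon<1$. By Lemma~\ref{lem-perturb}, and since $\alpha$ is arbitrary, it suffices to show that $A(n)$ is bounded. Let $E$ be a constant bounding the number of edges of the polytopes $P_\tau$. Let $q_0=2,q_1,\dots,q_{E+1}$ be integers with $q_{t+1}\geq2q_t$, to be chosen later, and let $\sK$ be a generic family of $n\geq q_{E+1}$ polyhedra which are $(k,\alpha)$-blunt.

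Each regular vertex of level zero is a vertex of some $P_\tau$, and each $P_\tau$ has $O(1)$ vertices. So it suffices to count the tuples $\tau$ for which $P_\tau$ has a regular vertex $x$ of level zero. For such a tuple, there is an index $0\leq t\leq E$ such that no edge of $P_\tau$ has its load in the interval $(q_t,q_{t+1}]$. We count the tuples with a given $t$.

If all the edges have load at most $q_t$, Lemma~\ref{lem-sample}(ii) applies. Otherwise, since the graph of $P_\tau$ is connected, we can walk from $x$ along edges of load at most $q_t$ to a vertex $y$ incident to an edge $e$ of load greater than $q_{t+1}$. At most $q_t$ members outside $\tau$ contain $y$, because either $y=x$ or $y$ lies on an edge of load at most $q_t$.

If $y$ is singular, then $\tau$ is a subset of the at most $q_t+d$ members containing $y$. There are thus $O(2^{q_t}n^{d-1})$ such tuples.

Assume now that $y$ is regular. The edge $e$ lies on a line $\ell$, which is the intersection of walls of $d-1$ members of $\tau$. Let $K$ be the remaining member, so that $y$ is an endpoint of $\ell\cap K$. Moving along $e$ from $y$, we enter more than $q_{t+1}-q_t$ new members. The points of entry are regular vertices, and they are distinct by genericity. Apart from its own $d$ members, the $i$-th of these points can lie only in $K$, in the members outside $\tau$ containing $y$, and in the $i-1$ members entered before. So its level is at most $q_t+i$. We charge $\tau$ to the first $q_{t+1}-q_t\geq q_{t+1}/2$ points of entry, all of which have level at most $q_{t+1}$.

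We claim that a regular vertex $z$ receives at most $2d(q_t+1)$ charges. There are $d$ choices for the line $\ell$ through $z$, and two choices for the side of $z$ on which $y$ lies. Once these are fixed, the tuples charging $z$ have distinct members $K$, and each such member contains the segment from its vertex $y$ to $z$. Consider the tuple whose vertex $y$ is nearest to $z$. This vertex lies in the members $K$ of all the other tuples, so there are at most $q_t$ of them. This proves the claim.

By Lemma~\ref{lem-sample}(i), the number of tuples with $y$ regular is therefore
\[
O\Big(\frac{q_t}{q_{t+1}}\,q_{t+1}^{1-\varepsilon}A(n)\,n^a\Big)=O\big(q_t\,q_{t+1}^{-\varepsilon}A(n)\,n^a\big)\;.
\]
Summing over $t$, we obtain, for all $n\geq q_{E+1}$,
\[
V_{k,\alpha}(n)\leq C_1n^{d-1}+C_2\Big(\sum_{0\leq t\leq E}q_t\,q_{t+1}^{-\varepsilon}\Big)A(n)\,n^a\;,
\]
where $C_1$ depends on the numbers $q_t$ but $C_2$ does not. Choose $q_1,\dots,q_{E+1}$ successively, so large that $C_2\,q_t\,q_{t+1}^{-\varepsilon}\leq1/(2E+2)$ for each $t$. Then $V_{k,\alpha}(n)/n^a\leq C_1+A(n)/2$ for $n\geq q_{E+1}$. Since $A$ is non-decreasing, we get
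\[
A(n)\leq\max\big(A(q_{E+1}),\,C_1+A(n)/2\big)\;,
\]
and so $A(n)\leq\max(A(q_{E+1}),2C_1)$ for all $n$.
\end{proof}

The bound for fat objects is now immediate.

\begin{theorem}\label{th-fat}
Let $d\geq2$ and $\varepsilon>0$. The union of $n$ convex $\alpha$-fat polytopes of $\R^d$ in general position, each with at most $k$ facets, has complexity $O(n^{d-1+\varepsilon})$. The constant depends only on $d$, $k$, $\alpha$ and $\varepsilon$. The same holds for $\alpha$-fat prisms.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem-reduce} and Theorem~\ref{th-blunt}, there are $O(n^{d-1+\varepsilon})$ regular vertices of level zero. As noted in Section~\ref{sec-prelim}, the union has $O(n^{d-1})$ other vertices.
\end{proof}

In particular, Theorem~\ref{th-fat} applies to cubes of arbitrary sizes and orientations, and to fat simplices. The following simple construction shows that the exponent cannot be lowered.

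\begin{example}\label{ex-cubes}
Write the points of $\R^d$ as $(z_1,\dots,z_{d-1},y)$. Consider the half-space $\{y\geq1/2\}$, together with the right-angled wedges
\[
\{y\geq|z_j-2t|\}\;,\qquad1\leq j\leq d-1\;,\quad1\leq t\leq p\;.
\]
The $(2p)^{d-1}$ points with $y=1/2$ and $z_j=2t_j\pm1/2$, where $1\leq t_j\leq p$ for all $j$, are regular vertices of level zero. Inside a ball containing all these points, each of the $(d-1)p+1$ polyhedra coincides with a cube, and the cubes may be taken with the same side length. Small generic translations put the cubes in general position and preserve these vertices. Hence the union of $n$ congruent cubes of $\R^d$ can have complexity $\Omega(n^{d-1})$.
\end{example}

\begin{remark}
Let $P$ be a fixed polytope of $\R^d$ with non-empty interior, let $F$ be a flat of codimension at least two, and let $r>0$. Then $F+rP$ is a prism whose cross-section is an orthogonal projection of $rP$. Its fatness and its number of facets are bounded in terms of $P$. So, for any polyhedral norm, the union of $n$ neighborhoods of such flats in general position, with arbitrary radii, has complexity $O(n^{d-1+\varepsilon})$. The example of slabs shows that hyperplanes must be excluded.
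\end{remark}

\begin{remark}
The factor $n^\varepsilon$ comes only from the charging argument of this section, and we do not know whether it can be replaced by a power of $\log n$. The flatness of the facets is used in an essential way in Lemma~\ref{lem-partner}, where the same normal serves at all the vertices of a facet. For this reason, the proof does not apply to curved objects.
\end{remark}

\end{document}
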